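\documentclass{amsart}
\usepackage{amssymb}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{The diameter of integer hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the diameter of the integer hull of a rational polyhedron is at most quasi-polynomial in the size of the system that describes the polyhedron. More precisely, if the subdeterminants of an $m\times d$ integer matrix $A$ are at most $\Delta$ in absolute value, then the convex hull of the integer, or mixed-integer, solutions of $Ax\leq b$ has diameter at most $m^{O(\log d+\log\log\Delta)}$ for every integer vector $b$. This extends the Kalai--Kleitman bound from linear to integer programming. It follows that a lattice polytope cut out from the lattice points of $[0,k]^d$ by $m$ inequalities has diameter at most $(m+d)^{O(\log d+\log\log k)}$.
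\end{abstract}
\maketitle

\section{Introduction}\label{sec.1}

The integer hull of a polyhedron $P$ in $\mathbb{R}^d$ is the convex hull of $P\cap\mathbb{Z}^d$. Every lattice polytope is an integer hull, and every integer program is a linear program over one. These objects are much more intricate than the polyhedra they come from. For instance, the integer hull of a triangle can have arbitrarily many vertices \cite{Rubin}. It is shown in \cite{CHKM}, following \cite{HL,Shevchenko}, that if $P$ is described by $m$ inequalities of binary size at most $\varphi$, then its integer hull has at most
\begin{equation}\label{eq.vertices}
2m^d(6d^2\varphi)^{d-1}
\end{equation}
vertices, and in \cite{BHL} that the exponent of $\varphi$ cannot be lowered.

We are interested in the diameter $\delta(P)$ of a pointed polyhedron $P$, the largest number of edges that may be needed to travel from one vertex of $P$ to another. Two kinds of bounds have been studied, mainly in relation with the simplex method. The first kind is in terms of facets. Kalai and Kleitman \cite{KK} proved that a $d$-dimensional polyhedron with $n$ facets satisfies
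\begin{equation}\label{eq.KK}
\delta(P)\leq n^{\log_2d+2}\mbox{,}
\end{equation}
and this was refined in \cite{Todd,Sukegawa,LGY}. There is a bound that is polynomial in $d$ and in the subdeterminants of the constraint matrix \cite{BDEHN}, but no bound is known that is polynomial in the binary size of that matrix (see \cite{Santos}). The second kind is in terms of coordinates. Extending a result of Naddef \cite{Naddef}, Kleinschmidt and Onn \cite{KO} proved that a lattice polytope contained in $[0,k]^d$ satisfies
\begin{equation}\label{eq.KO}
\delta(P)\leq kd\mbox{,}
\end{equation}
and this was refined in \cite{DM,DP}. A power of $k$ is unavoidable here: Deza, Pournin, and Sukegawa \cite{DPS} showed that the primitive zonotopes of \cite{DMO} reach a diameter of order $k^{d/(d+1)}$ when $d$ is fixed.

For the integer hull of a system of inequalities, all three estimates can be exponential in the size of the system. The first is exponential in $d$, the second involves the number of facets of the integer hull, and the third involves the coordinates themselves rather than their number of digits. In this paper we establish a quasi-polynomial bound. To our knowledge, no subexponential bound was known. The result also covers the case when only some of the variables are required to be integers.

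\begin{thm}\label{thm.main}
Consider an $m\times d$ integer matrix $A$ of rank $d$ whose subdeterminants are at most $\Delta$ in absolute value, a vector $b$ in $\mathbb{Z}^m$, and an integer $p$ such that $0\leq p\leq d$. If the polyhedron
$$
Q=\mathrm{conv}\left\{x\in\mathbb{Z}^p\times\mathbb{R}^{d-p}:Ax\leq b\right\}
$$
is not empty, then
$$
\delta(Q)\leq\left(72\,d^2\log_2(2d\Delta)\right)^{2\log_2m+3}\mbox{.}
$$
\end{thm}

This bound does not depend on $b$. It can be written as $m^{O(\log d+\log\log\Delta)}$, so it is at most $N^{O(\log N)}$ when $A$ has binary size $N$. If the entries of $A$ belong to $\{-1,0,1\}$, as for multi-way transportation or multicommodity flow problems, then $\Delta\leq d!$ and the bound is $m^{O(\log d)}$. It then has the same form as (\ref{eq.KK}), except that $m$ counts the constraints of the integer program instead of the facets of $Q$. For a knapsack problem with $d$ unbounded integer variables and weights at most $w$, the bound is $(d\log w)^{O(\log d)}$.

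Theorem \ref{thm.main} has the following consequence for lattice polytopes, where no assumption is made on the coefficients of the inequalities.

\begin{cor}\label{cor.main}
If $Q$ is the convex hull of the lattice points of $[0,k]^d$ that satisfy $m$ given linear inequalities with real coefficients, then
$$
\delta(Q)\leq\left(288\,d^4\log_2(2dk)\right)^{2\log_2(m+2d)+3}\mbox{.}
$$
\end{cor}

Hence the growth in $k$ exhibited in \cite{DPS} only occurs for lattice polytopes whose lattice points take many inequalities to describe, in the sense of \cite{KW}. We will see that the dependence on $\log k$ cannot be removed. We do not obtain a polynomial bound. Such a bound would imply one for all rational polyhedra in terms of their binary size. Our paths are also not required to be monotone, a requirement that can make paths in lattice polytopes exponentially longer \cite{Black}.

The proof follows the halving argument of \cite{KK}, in the layered form given to it in \cite{EHRR}. That argument proceeds by induction on faces, but a vertex of $Q$ need not satisfy any of the $m$ inequalities with equality. We therefore replace faces by caps, which are sets of vertices where a weighted sum of slacks is small. Three things then need to be done: to bound distances when a cap cannot be shrunk any more, to bound the number of times it can be shrunk, and to compensate for the slight enlargement that comes with each shrinking step. Caps are introduced in Section \ref{sec.2}, and these three points are addressed in Sections \ref{sec.3}, \ref{sec.4}, and \ref{sec.5}, the last of which ends with the proof of Theorem \ref{thm.main}. Corollary \ref{cor.main} and a lower bound are established in Section \ref{sec.6}.

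\section{The vertices of integer hulls}\label{sec.2}

From now on, and until the end of Section \ref{sec.5}, $A$, $b$, $p$, $\Delta$, and $Q$ are as in Theorem \ref{thm.main}. Note that $\Delta\geq1$. We denote by $a_1,\ldots,a_m$ the rows of $A$, by $G$ the group $\mathbb{Z}^p\times\mathbb{R}^{d-p}$, and by
$$
s_i(x)=b_i-a_i\cdot x
$$
the slack of the $i$-th inequality at a point $x$. By a theorem of Meyer \cite{Meyer}, $Q$ is a polyhedron. It is pointed because $A$ has rank $d$, and its vertices belong to $G$. The graph of $Q$ consists of its vertices and bounded edges, and the distance between two vertices is always measured in that graph.

\begin{lem}\label{lem.slack}
If $x$ is a vertex of $Q$, then $s_i(x)$ is either equal to $0$ or at least $1/\Delta$.
\end{lem}
\begin{proof}
This is immediate when $p=d$. Otherwise, consider the solutions of $Ay\leq b$ that have the same first $p$ coordinates as $x$. They form a polyhedron contained in $Q$, of which $x$ is therefore a vertex. Hence the last $d-p$ coordinates of $x$ solve a system whose matrix is a non-singular submatrix of $A$ and whose right-hand side is integral. By Cramer's rule, $qx\in\mathbb{Z}^d$ for some positive integer $q\leq\Delta$, and $qs_i(x)$ is a non-negative integer.
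\end{proof}

The next lemma combines the reflection argument of \cite{HL,Shevchenko} with the decomposition of a vector into circuits used in \cite{CGST,Graver}.

\begin{lem}\label{lem.reflection}
If $x$ is a vertex of $Q$ and $e$ is a non-zero vector in $G$, then there exists an index $i$ such that
$$
s_i(x)<\min\left\{|a_i\cdot e|,d\Delta\right\}\mbox{.}
$$
\end{lem}
\begin{proof}
Consider the cone of the vectors $y$ such that $a_i\cdot y\geq0$ whenever $a_i\cdot e\geq0$ and $a_i\cdot y\leq0$ whenever $a_i\cdot e\leq0$. This cone is pointed and contains $e$. Each of its extreme rays is orthogonal to $d-1$ linearly independent rows of $A$. It is therefore spanned by an integer vector $g$ whose coordinates are, up to sign, the maximal minors of these rows. Each product $a_i\cdot g$ is then either $0$ or, up to sign, a subdeterminant of $A$. By Carath\'eodory's theorem, $e=\sum_j\mu_jg_j$ for at most $d$ such vectors $g_j$ and positive coefficients $\mu_j$. By the choice of the cone,
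$$
|a_i\cdot e|=\sum_j\mu_j|a_i\cdot g_j|
$$
for all $i$. Take $f=g_j$ if some coefficient $\mu_j$ is at least $1$, and $f=e$ otherwise. In both cases, $f$ is a non-zero vector in $G$ and
$$
|a_i\cdot f|\leq\min\left\{|a_i\cdot e|,d\Delta\right\}
$$
for all $i$. Since $x$ is a vertex of $Q$, one of the points $x+f$ and $x-f$ violates an inequality of the system. For that inequality, $s_i(x)<|a_i\cdot f|$.
\end{proof}

Let us now define caps. By a \emph{sequence}, we mean a possibly empty list
$$
\sigma=\left((i_1,t_1),\ldots,(i_n,t_n)\right)
$$
where each $i_j$ belongs to $\{1,\ldots,m\}$ and each $t_j$ is a non-negative number. An index may appear several times. The terms such that $t_j=0$ determine a possibly empty face of $Q$ and a linear subspace of $\mathbb{R}^d$:
\begin{align*}
F_\sigma&=\{x\in Q:s_{i_j}(x)=0\mbox{ whenever }t_j=0\}\mbox{,}\\
E_\sigma&=\{e\in\mathbb{R}^d:a_{i_j}\cdot e=0\mbox{ whenever }t_j=0\}\mbox{.}
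\end{align*}
The other terms determine an affine function and a seminorm:
$$
\phi_\sigma(x)=\sum_{t_j>0}\frac{s_{i_j}(x)}{t_j}\qquad\mbox{and}\qquad\|e\|_\sigma^2=\sum_{t_j>0}\left(\frac{a_{i_j}\cdot e}{t_j}\right)^2\mbox{.}
$$
We denote by $B_\sigma$ the set of the vectors $e$ in $E_\sigma$ such that $\|e\|_\sigma\leq1$. For any $\theta\geq0$, the \emph{cap} $V_\sigma(\theta)$ is the set of the vertices $x$ of $F_\sigma$ such that $\phi_\sigma(x)\leq\theta$. When $\sigma$ is empty, that cap contains all the vertices of $Q$.

We will use two standard facts about a pointed polyhedron (see \cite{Schrijver}). Its graph is connected. Moreover, if an affine function is bounded below on it, then any vertex is joined to the face where that function is minimal by a path along which the function strictly decreases.

\begin{lem}\label{lem.connected}
Any two vertices in $V_\sigma(\theta)$ are joined by a path in the graph of $Q$ whose vertices all belong to $V_\sigma(\theta)$.
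\end{lem}
\begin{proof}
The function $\phi_\sigma$ is non-negative on $F_\sigma$. From each of the two vertices, follow a decreasing path to the face of $F_\sigma$ where $\phi_\sigma$ is minimal, and join the ends of these paths within that face.
\end{proof}

\section{Distances in narrow caps}\label{sec.3}

Call a sequence $\sigma$ \emph{narrow} when $B_\sigma\cap G=\{0\}$. We show in this section that the vertices in the caps of a narrow sequence are close to one another. The idea is to round $\phi_\sigma$ to a function whose values at the vertices differ by integers, much as objective functions are rounded in \cite{DM2,FT}. This is made possible by the following transference theorem of Banaszczyk \cite{Banaszczyk}. In its statement, $\Lambda^*$ is the set of the linear forms on $E$ that take integer values on $\Lambda$, and linear forms are measured with the dual norm.

\begin{thm}[Banaszczyk]\label{thm.B}
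Let $\Lambda$ be a lattice that spans a Euclidean space $E$ of dimension $r\geq1$. If all the non-zero vectors in $\Lambda$ have norm at least $1$, then $\Lambda^*$ contains $r$ linearly independent forms of norm at most $r$, and every linear form on $E$ is at distance at most $r/2$ from $\Lambda^*$.
\end{thm}

\begin{lem}\label{lem.narrow}
If $\sigma$ is narrow, then the distance between any two vertices in $V_\sigma(\theta)$ is at most $9d^2\theta$.
\end{lem}
\begin{proof}
Denote by $\Lambda$ the group $G\cap E_\sigma$, by $E$ its linear span, and by $r$ the dimension of $E$. The face $F_\sigma$ is the convex hull of the points of $G$ that it contains, and any two of these points differ by a vector in $\Lambda$. Hence $F_\sigma$ lies in a translate of $E$, and we can assume that $r\geq1$.

Since $B_\sigma$ is a neighborhood of $0$ in $E_\sigma$ and $\sigma$ is narrow, $\Lambda$ is discrete. It is therefore a lattice in $E$. If $\|\cdot\|_\sigma$ vanished on a line of $E$, then $B_\sigma\cap E$ would have infinite volume and, by Minkowski's theorem, it would contain a non-zero vector of $\Lambda$. So $\|\cdot\|_\sigma$ is a Euclidean norm on $E$, and Theorem \ref{thm.B} applies to $\Lambda$.

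In the rest of the proof, $j$ ranges over the indices such that $t_j>0$. The map that sends $e$ to the vector with coordinates $a_{i_j}\cdot e/t_j$ is an isometric embedding of $E$ into a Euclidean coordinate space. As a consequence, any linear form on $E$ of norm at most $r/2$ can be written as
$$
e\mapsto\sum_j\beta_j\frac{a_{i_j}\cdot e}{t_j}
$$
where $|\beta_j|\leq r/2$ for all $j$. By Theorem \ref{thm.B}, these coefficients can be chosen in such a way that the linear part of
$$
\psi=\sum_j(r+\beta_j)\frac{s_{i_j}}{t_j}
$$
takes integer values on $\Lambda$. The values of $\psi$ at any two vertices of $F_\sigma$ then differ by an integer. Moreover, since slacks are non-negative on $Q$,
\begin{equation}\label{eq.sandwich}
0\leq\frac{r}{2}\phi_\sigma(x)\leq\psi(x)\leq\frac{3r}{2}\phi_\sigma(x)
\end{equation}
for every point $x$ in $F_\sigma$.

Let $F$ be the face of $F_\sigma$ where $\psi$ is minimal, and consider a vertex $x$ in $V_\sigma(\theta)$. There is a path from $x$ to $F$ along which $\psi$ strictly decreases. It decreases by at least $1$ along each edge, so by (\ref{eq.sandwich}) this path has at most $3r\theta/2$ edges.

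It remains to bound the diameter of $F$. On that face $\psi$ is at most $\psi(x)$, and (\ref{eq.sandwich}) shows that $\phi_\sigma$ is at most $3\theta$. Any two points $y$ and $z$ in $F$ thus satisfy
$$
\|y-z\|_\sigma\leq\sum_j\frac{|s_{i_j}(y)-s_{i_j}(z)|}{t_j}\leq\phi_\sigma(y)+\phi_\sigma(z)\leq6\theta\mbox{.}
$$
Pick a vertex $z$ of $F$ and linearly independent forms $f_1,\ldots,f_r$ in $\Lambda^*$ of norm at most $r$. The map
$$
y\mapsto\left(f_1(y-z),\ldots,f_r(y-z)\right)
$$
is an affine isomorphism from $F$ to a lattice polytope in $\mathbb{R}^r$ whose width along each coordinate is at most $6r\theta$. By (\ref{eq.KO}), the diameter of $F$ is at most $6r^2\theta$. Hence the distance between two vertices in $V_\sigma(\theta)$ is at most $3r\theta+6r^2\theta$, which is not greater than $9d^2\theta$.
\end{proof}

\section{Shrinking a cap}\label{sec.4}

We now describe how a sequence that is not narrow can be extended. For any sequence $\sigma$ and any index $i$, denote
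$$
\omega_i(\sigma)=\sup\{a_i\cdot e:e\in B_\sigma\}\qquad\mbox{and}\qquad\tau_i(\sigma)=\min\{\omega_i(\sigma),d\Delta\}\mbox{.}
$$
Note that $\omega_i(\sigma)$ is non-negative and may be infinite. We say that $i$ is \emph{$\sigma$-tight} at a vertex $x$ of $Q$ when $s_i(x)<\tau_i(\sigma)$. This notion will play the role that the incidence of a vertex and a facet plays in \cite{KK}.

If $\tau_i(\sigma)$ is positive, we denote by $\sigma i$ the sequence obtained by appending to $\sigma$ the term $(i,t)$, where
$$
t=\left\{
\begin{array}{ll}
\tau_i(\sigma)&\mbox{if }\tau_i(\sigma)>1/\Delta\mbox{,}\\
0&\mbox{otherwise.}
\end{array}
\right.
$$
A sequence is called \emph{admissible} when it can be built from the empty sequence by steps of that form.

\begin{lem}\label{lem.step}
For any sequence $\sigma$ and any $\theta\geq0$, the following hold.
\begin{itemize}
\item[(i)] If $\sigma'$ is obtained by appending terms to $\sigma$, then $V_{\sigma'}(\theta)\subset V_\sigma(\theta)$, and an index that is $\sigma'$-tight at a vertex is also $\sigma$-tight at that vertex.
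\item[(ii)] If $i$ is $\sigma$-tight at a vertex $x$ in $V_\sigma(\theta)$, then $\sigma i$ is defined and $x$ belongs to $V_{\sigma i}(\theta+1)$.
\item[(iii)] If $Q$ has a vertex at which no index is $\sigma$-tight, then $\sigma$ is narrow.
\end{itemize}
\end{lem}
\begin{proof}
Assertion (i) holds because $F_{\sigma'}\subset F_\sigma$, $B_{\sigma'}\subset B_\sigma$, and $\phi_{\sigma'}\geq\phi_\sigma$ on $Q$.

In the setting of (ii), $\tau_i(\sigma)>s_i(x)\geq0$, so $\sigma i$ is defined. If $\tau_i(\sigma)>1/\Delta$, then $F_{\sigma i}=F_\sigma$ and the new term contributes less than $1$ to $\phi_{\sigma i}(x)$. Otherwise, $s_i(x)=0$ by Lemma \ref{lem.slack}, so $x$ belongs to $F_{\sigma i}$, and $\phi_{\sigma i}=\phi_\sigma$.

For (iii), assume that $B_\sigma\cap G$ contains a non-zero vector $e$. As $B_\sigma$ is centrally symmetric, $|a_i\cdot e|\leq\omega_i(\sigma)$ for all $i$. Lemma \ref{lem.reflection} then provides a $\sigma$-tight index at every vertex of $Q$.
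\end{proof}

The length of an admissible sequence can be bounded independently of $m$ and $b$ by a volume argument, as in the analysis of the ellipsoid method. Denote
\begin{equation}\label{eq.D}
D=\left\lfloor36\,d^2\log_2(2d\Delta)\right\rfloor\mbox{.}
\end{equation}

\begin{lem}\label{lem.depth}
An admissible sequence has fewer than $D$ terms.
\end{lem}
\begin{proof}
For any sequence $\sigma$, let $K_\sigma$ be the subspace orthogonal to all the rows $a_{i_j}$ whose index appears in $\sigma$. This is the set of the vectors in $E_\sigma$ at which $\|\cdot\|_\sigma$ vanishes. Hence $\omega_i(\sigma)$ is finite if and only if $a_i$ is orthogonal to $K_\sigma$. Neither $E_\sigma$ nor $K_\sigma$ grows when a term is appended to $\sigma$. We distinguish three kinds of steps from $\sigma$ to $\sigma i$, where $(i,t)$ is the appended term.

If $t=0$, then $\dim E_{\sigma i}<\dim E_\sigma$, because $\omega_i(\sigma)$ is positive. If $t>0$ and $\omega_i(\sigma)$ is infinite, then $\dim K_{\sigma i}<\dim K_\sigma$. An admissible sequence is therefore built with at most $2d$ steps of these two kinds. In the remaining steps, $t>0$ and $\omega_i(\sigma)$ is finite, so that $E_\sigma$ and $K_\sigma$ are both unchanged.

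Consider a run of $n$ consecutive steps of the third kind that starts from an admissible sequence $\sigma$. The square of $\|\cdot\|_\sigma$ induces a positive definite quadratic form on $E_\sigma/K_\sigma$. A step from $\rho$ to $\rho i$ in the run adds to the current quadratic form the square of the linear form $e\mapsto a_i\cdot e/t$, whose dual norm $\omega_i(\rho)/t$ is at least $1$. This multiplies the determinant of the quadratic form by
$$
1+\left(\frac{\omega_i(\rho)}{t}\right)^2\geq2\mbox{.}
$$
The whole run thus multiplies that determinant by at least $2^n$.

Now observe that each row $a_i$ used in the run is orthogonal to $K_\sigma$. It is therefore a linear combination of at most $d$ linearly independent rows $a_{i_j}$ whose indices appear in $\sigma$. By Cramer's rule, the coefficients in that combination are at most $\Delta$ in absolute value. Since $\sigma$ is admissible, $t_j\leq d\Delta$ for all $j$, and any vector $e$ in $E_\sigma$ satisfies
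$$
|a_{i_j}\cdot e|\leq t_j\|e\|_\sigma\leq d\Delta\|e\|_\sigma\mbox{.}
$$
It follows that $|a_i\cdot e|\leq d^2\Delta^2\|e\|_\sigma$. As $t>1/\Delta$, each step in the run adds at most $d^4\Delta^6\|e\|_\sigma^2$ to the value of the quadratic form at $e$. Comparing the determinants at the two ends of the run yields
$$
2^n\leq\left(1+nd^4\Delta^6\right)^d\mbox{.}
$$
Write $y=n/d$. Since $1+y\leq2^{1+y/2}$, we obtain
$$
2^y\leq(1+y)(d\Delta)^6\leq2^{1+y/2}(d\Delta)^6\mbox{,}
$$
and consequently $n\leq d\left(12\log_2(2d\Delta)-10\right)$.

The steps of the third kind form at most $2d+1$ maximal runs. Hence the number of terms in an admissible sequence is at most
$$
2d+(2d+1)d\left(12\log_2(2d\Delta)-10\right)\leq36\,d^2\log_2(2d\Delta)-28\,d^2\mbox{,}
$$
which is less than $D$.
\end{proof}

\section{An upper bound on the diameter of integer hulls}\label{sec.5}

Fix a vertex $u$ of $Q$, and call \emph{level} of a vertex its distance to $u$. By an \emph{interval}, we mean a possibly empty finite set of consecutive integers. We say that a cap \emph{covers} an interval $J$ when it contains a vertex of level $j$ for every $j$ in $J$. The levels of adjacent vertices differ by at most $1$. Hence, by Lemma \ref{lem.connected}, a cap that contains vertices of levels $\alpha$ and $\beta$ covers every interval that lies between $\alpha$ and $\beta$.

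Denote by $I(J,\sigma,\theta)$ the set of the indices that are $\sigma$-tight at one or more of the vertices in $V_\sigma(\theta)$ whose level belongs to $J$. This set can only grow with $J$ and with $\theta$. By Lemma \ref{lem.step}(i), it can only shrink when terms are appended to $\sigma$.

In the following statement, $M$ stands for $2D$, where $D$ is given by (\ref{eq.D}). Note that tight indices are counted in a larger cap than the one required to cover $J$. This margin is what absorbs the increases of $\theta$ caused by Lemma \ref{lem.step}(ii).

\begin{lem}\label{lem.main}
Consider an admissible sequence $\sigma$, a number $\theta\geq0$, an integer $h\geq0$, and an interval $J$ covered by $V_\sigma(\theta)$. If
$$
\left|I\!\left(J,\sigma,\theta+M^h-1\right)\right|<2^h\mbox{,}
$$
then $|J|\leq9d^2M^h\!\left(\theta+M^h\right)$.
\end{lem}
\begin{proof}
We can assume that $J$ is not empty, and we proceed by induction on $h$. If $h=0$, then $I(J,\sigma,\theta)$ is empty. As $V_\sigma(\theta)$ covers $J$, it contains a vertex at which no index is $\sigma$-tight, and $\sigma$ is narrow by Lemma \ref{lem.step}(iii). That cap also contains vertices of levels $\min J$ and $\max J$, whose distance is at least $|J|-1$. By Lemma \ref{lem.narrow},
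$$
|J|\leq9d^2\theta+1\leq9d^2(\theta+1)\mbox{.}
$$

Now assume that $h\geq1$, and denote $\theta_\ell=\theta+\ell M^{h-1}$. Starting with $J_0=J$ and $\sigma_0=\sigma$, we build nested non-empty intervals $J_\ell$ and admissible sequences $\sigma_\ell$, such that $\sigma_\ell$ is obtained by appending $\ell$ terms to $\sigma$ and $V_{\sigma_\ell}(\theta_\ell)$ covers $J_\ell$.

Suppose that $J_\ell$ and $\sigma_\ell$ have been built. By Lemma \ref{lem.depth}, $\ell\leq D-1$, so
\begin{equation}\label{eq.margin}
\theta_\ell+M^{h-1}\leq\theta+DM^{h-1}\leq\theta+M^h\mbox{.}
\end{equation}
Denote $\eta=\theta_\ell+M^{h-1}-1$. According to (\ref{eq.margin}), $I(J_\ell,\sigma_\ell,\eta)$ is a subset of $I(J,\sigma,\theta+M^h-1)$. In particular,
\begin{equation}\label{eq.few}
|I(J_\ell,\sigma_\ell,\eta)|<2^h\mbox{.}
\end{equation}

Let $J_\ell^-$ be the longest, possibly empty, initial segment of $J_\ell$ such that
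$$
|I(J_\ell^-,\sigma_\ell,\eta)|<2^{h-1}\mbox{,}
$$
and let $J_\ell^+$ be the longest final segment of $J_\ell$ with the same property. Both segments satisfy the assumptions of the lemma with $\sigma_\ell$, $\theta_\ell$, and $h-1$ in place of $\sigma$, $\theta$, and $h$. By induction and by (\ref{eq.margin}),
\begin{equation}\label{eq.pieces}
|J_\ell^\pm|\leq9d^2M^{h-1}\!\left(\theta_\ell+M^{h-1}\right)\leq9d^2M^{h-1}\!\left(\theta+M^h\right)\mbox{.}
\end{equation}

If $J_\ell=J_\ell^-\cup J_\ell^+$, the construction stops. Otherwise, let $J_{\ell+1}$ be the interval obtained by removing $J_\ell^-$ and $J_\ell^+$ from $J_\ell$. Denote by $\alpha$ and $\beta$ its smallest and largest elements. By the maximality of $J_\ell^-$ and $J_\ell^+$, each of the sets
$$
I(J_\ell^-\cup\{\alpha\},\sigma_\ell,\eta)\qquad\mbox{and}\qquad I(J_\ell^+\cup\{\beta\},\sigma_\ell,\eta)
$$
has at least $2^{h-1}$ elements. Both are contained in $I(J_\ell,\sigma_\ell,\eta)$, so by (\ref{eq.few}) they share an index $i$. In other words, $i$ is $\sigma_\ell$-tight at two vertices $x$ and $y$ in $V_{\sigma_\ell}(\eta)$, where the level of $x$ is at most $\alpha$ and that of $y$ is at least $\beta$. Take $\sigma_{\ell+1}=\sigma_\ell i$. Since $\eta+1=\theta_{\ell+1}$, Lemma \ref{lem.step}(ii) shows that $x$ and $y$ belong to $V_{\sigma_{\ell+1}}(\theta_{\ell+1})$. This cap therefore covers $J_{\ell+1}$, as required.

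Since $\ell$ never exceeds $D-1$, the construction stops after at most $D$ rounds. At that point, $J$ is the union of at most $2D=M$ intervals of the form $J_\ell^-$ or $J_\ell^+$. Summing (\ref{eq.pieces}) over these intervals gives the announced inequality.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Choose $u$ in such a way that some vertex of $Q$ has level $\delta(Q)$, and let $J=\{0,\ldots,\delta(Q)\}$. Take for $\sigma$ the empty sequence, and let $\theta=0$. The cap $V_\sigma(\theta)$ contains all the vertices of $Q$, so it covers $J$. Let $h=\lfloor\log_2m\rfloor+1$. There are only $m$ indices and $m<2^h$, so Lemma \ref{lem.main} applies. As $9d^2\leq M$, it yields
$$
\delta(Q)+1\leq9d^2M^{2h}\leq M^{2h+1}\leq M^{2\log_2m+3}\mbox{.}
$$
By (\ref{eq.D}), $M$ is at most $72\,d^2\log_2(2d\Delta)$, and the result follows.
\end{proof}

\section{Lattice polytopes described by few inequalities}\label{sec.6}

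In this section, $k$ is a positive integer. Corollary \ref{cor.main} is obtained from Theorem~\ref{thm.main} by a classical reduction of the coefficients.

\begin{proof}[Proof of Corollary \ref{cor.main}]
Consider one of the $m$ inequalities, and denote by $S$ the set of the points in $\{0,\ldots,k\}^d$ that satisfy it. Consider the following system in the unknowns $a\in\mathbb{R}^d$ and $\beta\in\mathbb{R}$:
$$
\begin{array}{ll}
a\cdot x-\beta\leq0&\mbox{for all }x\in S\mbox{,}\\
a\cdot x-\beta\geq1&\mbox{for all }x\in\{0,\ldots,k\}^d\setminus S\mbox{.}
\end{array}
$$
A large enough multiple of the original inequality provides a solution. The matrix of this system has rank $d+1$, so its set of solutions has a vertex. That vertex solves $d+1$ linearly independent equations whose coefficients are integers of absolute value at most $k$. Multiplying it by the absolute value of their determinant gives an integer solution of the system whose coordinates are, in absolute value, at most
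$$
(d+1)!\,k^{d+1}\leq(2dk)^{2d}\mbox{.}
$$

Replace each of the $m$ inequalities by an integer inequality obtained in this way, and add the $2d$ inequalities that define $[0,k]^d$. The integer hull of the resulting system is $Q$. Its matrix has rank $d$ and $m+2d$ rows, and its subdeterminants are bounded by
$$
\Delta=d!\,(2dk)^{2d^2}\leq(2dk)^{3d^2}\mbox{.}
$$
Hence $\log_2(2d\Delta)\leq4d^2\log_2(2dk)$, and the corollary follows from Theorem \ref{thm.main}.
\end{proof}

The dependence on $\log k$ in Corollary \ref{cor.main} cannot be avoided. This is shown by the following variant of the classical Fibonacci example from \cite{Rubin}.

\begin{prop}\label{prop.lower}
There are $2\lfloor d/2\rfloor$ inequalities such that the convex hull of the lattice points of $[0,k]^d$ that satisfy them has diameter at least $\lfloor d/2\rfloor\lfloor(\log_3k)/2\rfloor$.
\end{prop}
\begin{proof}
Diameters add under Cartesian products, so it suffices to treat the case $d=2$. Let $\gamma=(\sqrt5-1)/2$, and let $Q$ be the convex hull of the lattice points $(x,y)$ of $[0,k]^2$ such that $x\geq1$ and $y\leq\gamma x$. At each of these points,
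$$
q(x,y)=x^2-xy-y^2=(\gamma x-y)(x/\gamma+y)
$$
is a positive integer. Hence $Q$ lies in the strictly convex region where $x>0$ and $q(x,y)\geq1$, and any point of $Q$ at which $q$ equals $1$ is a vertex of $Q$. The map $(x,y)\mapsto(2x+y,x+y)$ preserves $q$. When it is iterated from $(1,0)$, it increases the first coordinate and at most triples it. Therefore $Q$ has more than $\log_3k$ vertices, and its diameter is at least $\lfloor(\log_3k)/2\rfloor$.
\end{proof}

Finally, consider a pointed polyhedron $\{x:Ax\leq b\}$ with integer data. Multiplying $b$ by a common denominator of the coordinates of its vertices gives a polyhedron that has the same graph and the same matrix, and that is its own integer hull. Any bound on the diameter of integer hulls in terms of $A$ is therefore also a bound on the diameter of polyhedra. In particular, making Theorem \ref{thm.main} polynomial in $m$ and $\log\Delta$, even just for $p=d$, would prove the polynomial Hirsch conjecture in its weak form, where the bound may depend on the binary size of the coefficients.

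\begin{thebibliography}{99}

\bibitem{Banaszczyk}
Wojciech Banaszczyk, \textsl{New bounds in some transference theorems in the geometry of numbers}, Mathematische Annalen \textbf{296} (1993), 625--635.

\bibitem{BHL}
Imre B\'ar\'any, Roger Howe and L\'aszl\'o Lov\'asz, \textsl{On integer points in polyhedra: a lower bound}, Combinatorica \textbf{12} (1992), 135--142.

\bibitem{Black}
Alexander E. Black, \textsl{Monotone diameters of lattice polytopes}, arXiv:2609.08647 (2026).

\bibitem{BDEHN}
Nicolas Bonifas, Marco Di Summa, Friedrich Eisenbrand, Nicolai H\"ahnle and Martin Niemeier, \textsl{On sub-determinants and the diameter of polyhedra}, Discrete \& Computational Geometry \textbf{52} (2014), 102--115.

\bibitem{CGST}
William Cook, Albertus M. H. Gerards, Alexander Schrijver and \'Eva Tardos, \textsl{Sensitivity theorems in integer linear programming}, Mathematical Programming \textbf{34} (1986), 251--264.

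\bibitem{CHKM}
William Cook, Mark Hartmann, Ravi Kannan and Colin McDiarmid, \textsl{On integer points in polyhedra}, Combinatorica \textbf{12} (1992), 27--37.

\bibitem{DM}
Alberto Del Pia and Carla Michini, \textsl{On the diameter of lattice polytopes}, Discrete \& Computational Geometry \textbf{55} (2016), 681--687.

\bibitem{DM2}
Alberto Del Pia and Carla Michini, \textsl{Short simplex paths in lattice polytopes}, Discrete \& Computational Geometry \textbf{67} (2022), 503--524.

\bibitem{DMO}
Antoine Deza, George Manoussakis and Shmuel Onn, \textsl{Primitive zonotopes}, Discrete \& Computational Geometry \textbf{60} (2018), 27--39.

\bibitem{DP}
Antoine Deza and Lionel Pournin, \textsl{Improved bounds on the diameter of lattice polytopes}, Acta Mathematica Hungarica \textbf{154} (2018), 457--469.

\bibitem{DPS}
Antoine Deza, Lionel Pournin and Noriyoshi Sukegawa, \textsl{The diameter of lattice zonotopes}, arXiv:1905.04750 (2019).

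\bibitem{EHRR}
Friedrich Eisenbrand, Nicolai H\"ahnle, Alexander Razborov and Thomas Rothvo\ss, \textsl{Diameter of polyhedra: limits of abstraction}, Mathematics of Operations Research \textbf{35} (2010), 786--794.

\bibitem{FT}
Andr\'as Frank and \'Eva Tardos, \textsl{An application of simultaneous Diophantine approximation in combinatorial optimization}, Combinatorica \textbf{7} (1987), 49--65.

\bibitem{Graver}
Jack E. Graver, \textsl{On the foundations of linear and integer linear programming I}, Mathematical Programming \textbf{9} (1975), 207--226.

\bibitem{HL}
Alan C. Hayes and David G. Larman, \textsl{The vertices of the knapsack polytope}, Discrete Applied Mathematics \textbf{6} (1983), 135--138.

\bibitem{KW}
Volker Kaibel and Stefan Weltge, \textsl{Lower bounds on the sizes of integer programs without additional variables}, Mathematical Programming \textbf{154} (2015), 407--425.

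\bibitem{KK}
Gil Kalai and Daniel Kleitman, \textsl{A quasi-polynomial bound for the diameter of graphs of polyhedra}, Bulletin of the American Mathematical Society \textbf{26} (1992), 315--316.

\bibitem{KO}
Peter Kleinschmidt and Shmuel Onn, \textsl{On the diameter of convex polytopes}, Discrete Mathematics \textbf{102} (1992), 75--77.

\bibitem{LGY}
Tianhao Liu, Dongdong Ge and Yinyu Ye, \textsl{A curved-path refinement of the Kalai--Kleitman diameter bound}, arXiv:2609.33434 (2026).

\bibitem{Meyer}
Robert R. Meyer, \textsl{On the existence of optimal solutions to integer and mixed-integer programming problems}, Mathematical Programming \textbf{7} (1974), 223--235.

\bibitem{Naddef}
Denis Naddef, \textsl{The Hirsch conjecture is true for $(0,1)$-polytopes}, Mathematical Programming \textbf{45} (1989), 109--110.

\bibitem{Rubin}
David S. Rubin, \textsl{On the unlimited number of faces in integer hulls of linear programs with a single constraint}, Operations Research \textbf{18} (1970), 940--946.

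\bibitem{Santos}
Francisco Santos, \textsl{Recent progress on the combinatorial diameter of polytopes and simplicial complexes}, TOP \textbf{21} (2013), 426--460.

\bibitem{Schrijver}
Alexander Schrijver, \textsl{Theory of linear and integer programming}, Wiley, 1986.

\bibitem{Shevchenko}
Valery N. Shevchenko, \textsl{On the number of extreme points in integer programming}, Kibernetika (1981), no.~2, 133--134.

\bibitem{Sukegawa}
Noriyoshi Sukegawa, \textsl{An asymptotically improved upper bound on the diameter of polyhedra}, Discrete \& Computational Geometry \textbf{62} (2019), 690--699.

\bibitem{Todd}
Michael J. Todd, \textsl{An improved Kalai--Kleitman bound for the diameter of a polyhedron}, SIAM Journal on Discrete Mathematics \textbf{28} (2014), 1944--1947.

\end{thebibliography}

\end{document}
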